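\documentclass[reqno, 12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[a4paper, hmargin=3cm, vmargin=3cm]{geometry}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ind}{\textup{ind}}
\newcommand{\sphere}[1]{\mathbb{S}^{#1}}
\newcommand{\CLd}[1]{n(#1;p,q)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{On geodesic chords between conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    We show that if the based loop space of a manifold has unbounded
    Betti numbers, then for every forward complete real-analytic Finsler
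    metric any two points, conjugate or not, are joined by infinitely many
    geometrically distinct geodesics.
    This answers a question of Tanaka from 1982 for analytic metrics.
    It follows that a closed analytic Finsler manifold of dimension at least
    two in which some pair of points is joined by only finitely many such
    geodesics is finitely covered by a manifold with the integral cohomology
    ring of a compact rank one symmetric space.
    The same conclusions hold for smooth metrics, unless the two points are
    conjugate to infinite order along a closed geodesic.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected forward complete Finsler manifold and let $p,q\in M$.
A \emph{chord} is a geodesic $[0,1]\to M$ from $p$ to $q$, and two chords are
\emph{geometrically distinct} when they have different images.
Following Allais \cite{All20}, we write $\CLd{\ell}$ for the number of
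geometrically distinct chords of length at most $\ell$.
This function can be bounded: on a round sphere, all chords between two
distinct non-antipodal points run along one great circle.
We would like to know on which manifolds this can happen.

We say that the based loop space $\Omega M$ has \emph{unbounded Betti numbers}
if, for some field $\K$,
\begin{equation*}
    \limsup_{j\to+\infty}\ \dim H_j(\Omega M;\K)=+\infty .
\end{equation*}
When $M$ is closed and simply connected, all these dimensions are finite, and
this is the usual meaning of the words. The following is known.

\begin{prop}[\cite{All20}, \cite{Tan82,CJ13}]\label{prop:known}
    One has $\CLd{\ell}\to+\infty$ as $\ell\to+\infty$ in each of the
    following cases:
    \begin{enumerate}[\upshape (a)]
        \item\label{it:allais} $\pi_1(M)$ is infinite and $M$ is not
            homotopy-equivalent to the circle;
        \item\label{it:cj} $\Omega M$ has unbounded Betti numbers and the
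            points $p$ and $q$ are not conjugate along any geodesic.
    \end{enumerate}
\end{prop}

Tanaka \cite[Problem~C]{Tan82} asked whether (\ref{it:cj}) holds for
\emph{all} pairs of points of a closed simply connected Riemannian manifold,
and the question is recorded as open in \cite{All20}.
We answer it for analytic metrics.
A Finsler metric on a real-analytic manifold is called \emph{analytic} if it
is real-analytic away from the zero section.

\begin{thm}\label{thm:analytic}
    Let $M$ be a manifold such that $\Omega M$ has unbounded Betti numbers.
    For every forward complete analytic Finsler metric on $M$,
    \begin{equation*}
        \lim_{\ell\to+\infty}\CLd{\ell}=+\infty,\quad \forall p,q\in M.
    \end{equation*}
\end{thm}

For closed manifolds, this leaves only the cohomology rings of the classical
examples.

\begin{thm}\label{thm:cross}
    Let $M$ be a closed analytic Finsler manifold of dimension at least $2$.
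    Suppose that $\CLd{\ell}$ is bounded for one pair of points $p,q\in M$.
    Then $\pi_1(M)$ is finite, and the universal cover of $M$ has the integral
    cohomology ring of a compact rank one symmetric space.
\end{thm}

All these rings occur, since the symmetric spaces themselves satisfy the
hypothesis. Theorem~\ref{thm:cross} has the cohomological conclusion of the
Bott--Samelson theorem \cite[Chapter~7]{Bes78} under a much weaker dynamical
assumption. Indeed, if all geodesics through $p$ are closed with a common
period, then $\CLd{\ell}$ is bounded for almost every $q$.

Analyticity is used only through the \L ojasiewicz inequality.
We say that a non-constant chord $t\mapsto\exp_p(tw)$ has \emph{finite order}
if there are $c,\nu>0$ such that, in a chart around $q$,
\begin{equation*}
    |\exp_p(w')-q|\geq c\,|w'-w|^{\nu}\quad\text{for all $w'$ close to $w$},
\end{equation*}
and that it has \emph{infinite order} otherwise.
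The case $\nu=1$ is the non-conjugate one.
Theorem~\ref{thm:analytic} is a consequence of the following statement about
smooth metrics.

\begin{thm}\label{thm:smooth}
    Let $M$ be a forward complete smooth Finsler manifold such that $\Omega M$
    has unbounded Betti numbers, and let $p,q\in M$.
    Then either $\CLd{\ell}\to+\infty$, or some closed geodesic through $p$
    and $q$ carries infinitely many chords of infinite order.
\end{thm}

The difficulty with conjugate points is the following.
One closed geodesic through $p$ and $q$ carries an infinite sequence of chords.
If these are degenerate, each of them can account for a large part of the
homology of $\Omega M$.
We bound this contribution uniformly along the sequence, by means of a local
result in which the metric plays no role.
The \emph{generic multiplicity} of a map germ counts the preimages near the
origin of a small value taken in a generic direction; see
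Section~\ref{se:def}.

\begin{thm}\label{thm:local}
    Let $\alpha:(\R^m,0)\to(\R^s,0)$ and $\beta:(\R^s,0)\to(\R^m,0)$ be smooth
    germs, and let $\Phi$ be a germ of smooth diffeomorphism of $(\R^s,0)$.
    There exists $\mu\in\N$ such that, for all $k\in\N$, the germ
    \begin{equation*}
        h_k:=\beta\circ\Phi^k\circ\alpha
    \end{equation*}
    either has infinite order or has generic multiplicity at most $\mu$.
\end{thm}

In particular, the local degrees of those $h_k$ which have finite order are
bounded. The restriction on the order cannot be removed, even for Riemannian
geodesic flows.

\begin{prop}\label{prop:example}
    There are a smooth Riemannian metric on $\sphere{3}$, two points $p,q$,
    and a closed geodesic through them carrying chords $t\mapsto\exp_p(tw_k)$,
    $k\in\N$, such that every $w_k$ is isolated in $\exp_p^{-1}(q)$ and the
    local degrees of $\exp_p$ at the points $w_k$ are unbounded.
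\end{prop}

We do not settle Tanaka's question for arbitrary smooth metrics.
Theorem~\ref{thm:smooth} reduces it to chords of infinite order, and
Proposition~\ref{prop:example} shows that these cannot be handled by a uniform
local bound.

The study of chords through the topology of $\Omega M$ goes back to Morse, and
Serre \cite{Ser51} showed that any two points of a closed Riemannian manifold
are joined by infinitely many geodesics. These may have finitely many images.
Tanaka modelled his question on the theorem of Gromoll and Meyer \cite{GM69}
for closed geodesics, whose proof has two ingredients: the linear growth of the
index under iteration, and a uniform bound on the local homology of the
iterates. Caponio and Javaloyes \cite{CJ13} established the first ingredient
for chords, which suffices when $p$ and $q$ are not conjugate.
The second one relies on the cyclic symmetry of an iterated closed geodesic,
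and chords have no such symmetry.
Theorem~\ref{thm:local} is our substitute for it.

Theorem~\ref{thm:local} is related to the theorem of Shub and Sullivan
\cite{SS74} on fixed point indices of iterates.
Its closest predecessor is a theorem of Arnold \cite{Arn93}: if $\Phi$ is a
germ of biholomorphism, the intersection multiplicities of $\Phi^k(X)$ with $Y$
are bounded, provided that they are finite.
Seigal and Yakovenko \cite{SY14} and Binyamini \cite{Bin15} reproved and
extended this result by observing that the Taylor coefficients of $\Phi^k$, as
functions of $k$, lie in a Noetherian ring. We use the same observation.
Their results do not apply to our problem, because an isolated real chord need
not be isolated after complexification.
For instance, the gradient of $(x_1^2+x_2^2)^2$ has an isolated real zero of
infinite complex multiplicity.
We deal with such zeros by a relation in the associated graded ring of the
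ideal of $h_k$ (Lemma~\ref{lem:relation}). The local ring in which we find it
is the one underlying the $j$-multiplicity of Achilles and Manaresi
\cite{AM93}.

\subsection*{Organisation of the paper}
Section~\ref{se:prelim} contains the definitions and the facts from Morse
theory that we need.
Theorem~\ref{thm:local} is proved in Section~\ref{se:germs}.
In Section~\ref{se:chords} we deduce Theorems~\ref{thm:smooth},
\ref{thm:analytic} and \ref{thm:cross}, and we construct the metric of
Proposition~\ref{prop:example}.

\section{Preliminaries}\label{se:prelim}

\subsection{Definitions and conventions on germs}\label{se:def}

Smooth means $C^\infty$, and $\N=\{0,1,2,\ldots\}$.
A smooth germ $h:(\R^m,0)\to(\R^m,0)$ has \emph{finite order} if
$|h(x)|\geq c|x|^\nu$ near $0$ for some $c,\nu>0$, and \emph{infinite order}
otherwise.
By the \L ojasiewicz inequality \cite[Chapter~IV]{Mal66}, an analytic germ with
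an isolated zero at the origin has finite order.

Given $\mu\in\N$, we call a direction $u\in\sphere{m-1}$ \emph{$\mu$-good} for
$h$ if there are a neighborhood $W$ of $0$ in $\R^m$, a neighborhood $U$ of $u$
in $\sphere{m-1}$ and $\varepsilon_0>0$ such that
\begin{equation}\label{eq:good}
    \#\{x\in W\ |\ h(x)=\varepsilon u'\}\leq\mu,\quad
    \forall u'\in U,\ \forall\varepsilon\in(0,\varepsilon_0).
\end{equation}
The set of $\mu$-good directions is open.
If it is dense, we say that $h$ has \emph{generic multiplicity at most $\mu$}.
None of these notions depends on the coordinates in the source.
In our applications the target is a fixed chart centered at $q$.

We will use the Malgrange preparation theorem in the following form
\cite[Chapter~V]{Mal66}.
Let $\Gamma$ be a smooth map germ sending its base point to $0$.
Suppose that the ring of smooth function germs in the source, divided by the
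ideal generated by the components of $\Gamma$, is spanned over $\R$ by finitely
many germs $e_a$.
Then every smooth function germ in the source can be written
$\sum_a e_a\,(g_a\circ\Gamma)$ with smooth germs $g_a$.

\subsection{Background on Finsler geodesics}\label{se:Finsler}

Let $F$ be a forward complete Finsler metric on a manifold $M$ of dimension
$m$; we refer to \cite{BCS} for the definitions.
The map $\exp_p$ is defined and continuous on all of $T_pM$, and it is smooth
away from $0$. If $F$ is analytic, then $\exp_p$ is analytic away from $0$.
We identify $w\in T_pM$ with the geodesic $t\mapsto\exp_p(tw)$, $t\in[0,1]$, of
length $F(w)$. The non-constant chords thus form the set
\begin{equation*}
    Z:=\exp_p^{-1}(q)\setminus\{0\}.
\end{equation*}

Let $\Omega_{p,q}$ be the space of $H^1$-paths $[0,1]\to M$ from $p$ to $q$.
It is homotopy-equivalent to $\Omega M$.
Chords are the critical points of the energy
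$E(\gamma)=\int_0^1F(\dot\gamma)^2\,\ud t$, and we set
$\Omega^{\ell}_{p,q}:=\{E<\ell^2\}\subset\Omega_{p,q}$.
The index $\ind(w)$ of a geodesic is the index of the second variation of $E$
with fixed end-points. It has the following standard properties.
\begin{enumerate}[(i)]
    \item\label{it:semi} Short geodesics have index $0$.
        The nullity of a geodesic $w\neq0$ is
        $\dim\ker \ud_w\exp_p\leq m-1$. Hence, for $w'$ close to $w$,
        \begin{equation*}
            \ind(w)\leq\ind(w')\leq\ind(w)+m-1.
        \end{equation*}
    \item\label{it:add} If a geodesic is cut into two arcs, its index is at
        least the sum of the indices of the arcs \cite[Section~3]{CJ13}.
    \item\label{it:morse} If $q'\neq p$ is a regular value of $\exp_p$, then
        for every field $\K$,
        \begin{equation*}
            \dim H_j(\Omega^\ell_{p,q'};\K)\leq
            \#\{w\in\exp_p^{-1}(q')\ |\ F(w)<\ell,\ \ind(w)=j\}.
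        \end{equation*}
\end{enumerate}
For the Morse inequalities (\ref{it:morse}), see \cite[\S\S16--17]{Mil63} in
the Riemannian case. In the Finsler case, see \cite{CJM10} or the reduction to
broken geodesics in \cite[Section~2.2]{All20}.
We will not need Morse theory at degenerate critical points.

\section{Generic multiplicity of iterated germs}\label{se:germs}

Throughout this section, $x=(x_1,\ldots,x_m)$ and $Y=(Y_1,\ldots,Y_m)$, and
rings are commutative with unit.

\subsection{A uniform relation}

Let $A$ be a ring and let $H=(H_1,\ldots,H_m)\in A[[x]]^m$ have no constant
term. By a \emph{relation of exponent $N\geq1$} for $H$ we mean identities
\begin{equation}\label{eq:relation}
    x_i^N\,P(x,H)=Q_i(x,H),\quad 1\leq i\leq m,
\end{equation}
where, for some $d\in\N$, the polynomial $P\in A[[x]][Y]$ is homogeneous of
degree $d$ in $Y$, the $Q_i\in A[[x]][Y]$ are homogeneous of degree $d+1$ in
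$Y$, and $P(0,Y)\in A[Y]$ is not zero.
Multiplying the $i$-th identity by $x_i$ turns a relation of exponent $N$ into
one of exponent $N+1$.
If $\chi:A\to\R$ is a ring homomorphism, $H^\chi\in\R[[x]]^m$ is obtained by
applying $\chi$ to the coefficients of $H$.

\begin{lem}\label{lem:relation}
    If $A$ is a Noetherian domain, then $H$ has a relation.
\end{lem}

\begin{proof}
    Let $R$ be the localization of the Noetherian domain $A[[x]]$ at the prime
    ideal $(x_1,\ldots,x_m)$. Its residue field is the fraction field $K$ of
    $A$. Its maximal ideal $\mathfrak m$ is generated by $m$ elements, so
    $\dim R\leq m$.
    Let $I\subset\mathfrak m$ be the ideal generated by $H_1,\ldots,H_m$, and
    let
    \begin{equation*}
        G:=\bigoplus_{d\geq0}I^d/I^{d+1}.
    \end{equation*}
    The associated graded ring of a proper ideal of a Noetherian local ring has
    the same Krull dimension as the ring \cite[Theorem~15.7]{Mat86}.
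    Thus $\dim G\leq m$.

    Let $\mathfrak k$ be the kernel of the graded surjection $R[Y]\to G$
    sending $Y_i$ to the class of $H_i$ in $I/I^2$.
    A homogeneous polynomial $S$ of degree $d$ lies in $\mathfrak k$ if and
    only if $S(H)\in I^{d+1}$.
    The ideal $\mathfrak p:=\mathfrak mR[Y]$ is prime, and
    $R[Y]/\mathfrak p=K[Y]$ has dimension $m$.
    So there is no prime ideal $\mathfrak q$ with
    $\mathfrak k\subset\mathfrak q\subsetneq\mathfrak p$, as this would give
    $\dim G\geq m+1$.
    Consequently, the ring
    $R[Y]_{\mathfrak p}/\mathfrak kR[Y]_{\mathfrak p}$ either is zero or has
    its maximal ideal as its only prime ideal.
    In both cases the $x_i$ are nilpotent in it.
    This means that there are $N\geq1$ and $P\in R[Y]\setminus\mathfrak p$ such
    that $x_i^NP\in\mathfrak k$ for all $i$.

    Since $\mathfrak k$ is homogeneous, we may replace $P$ by one of its
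    homogeneous components that is not in $\mathfrak p$. Let $d$ be its degree.
    Then $x_i^NP(H)\in I^{d+1}$, that is, $x_i^NP(H)=Q_i(H)$ with $Q_i\in R[Y]$
    homogeneous of degree $d+1$.
    We multiply $P$ and the $Q_i$ by a common denominator, which is a series
    with non-zero constant term. This gives (\ref{eq:relation}) over $A[[x]]$,
    and $P(0,Y)\neq0$ because $P\notin\mathfrak p$.
\end{proof}

\begin{lem}\label{lem:uniform}
    If $A$ is Noetherian, there exists $N\geq1$ such that $H^\chi$ has a
    relation of exponent $N$ for every ring homomorphism $\chi:A\to\R$.
\end{lem}

\begin{proof}
    Call an ideal of $A$ \emph{tame} if a single $N$ works for all $\chi$ that
    vanish on it. Suppose that the zero ideal is not tame, and let
    $\mathfrak a$ be maximal among the ideals that are not tame.
    Clearly $\mathfrak a\neq A$.
    If $ab\in\mathfrak a$, every $\chi$ vanishing on $\mathfrak a$ vanishes on
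    $\mathfrak a+(a)$ or on $\mathfrak a+(b)$. These two ideals cannot both be
    tame, so $a\in\mathfrak a$ or $b\in\mathfrak a$.
    Hence $\mathfrak a$ is prime.
    Replacing $A$ by $A/\mathfrak a$, we may assume that $A$ is a domain in
    which the zero ideal is the only one that is not tame.

    By Lemma~\ref{lem:relation}, $H$ has a relation (\ref{eq:relation}), of
    exponent $N_0$ say. Let $a\in A$ be a non-zero coefficient of $P(0,Y)$.
    If $\chi(a)\neq0$, applying $\chi$ to (\ref{eq:relation}) gives a relation
    of exponent $N_0$ for $H^\chi$.
    If $\chi(a)=0$, then $\chi$ vanishes on the tame ideal $(a)$, so $H^\chi$
    has a relation of some exponent $N_1$ independent of $\chi$.
    Thus $\max(N_0,N_1)$ works for all $\chi$, a contradiction.
\end{proof}

\subsection{From a relation to a count of preimages}

In the next lemma, the constants $c$ and $\nu$ in the definition of finite
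order do not enter the bound.

\begin{lem}\label{lem:count}
    Let $h:(\R^m,0)\to(\R^m,0)$ be a smooth germ of finite order whose Taylor
    series has a relation of exponent $N$.
    Then $h$ has generic multiplicity at most $N^m$.
\end{lem}

\begin{proof}
    By Borel's theorem, the coefficients of $P$ and of the $Q_i$ are the Taylor
    series of smooth functions of $x$. We keep the notation $P$, $Q_i$ for the
    resulting polynomials in $Y$ with smooth coefficients. The functions
    \begin{equation*}
        \rho_i(x):=x_i^NP(x,h(x))-Q_i(x,h(x))
    \end{equation*}
    are flat at $0$.
    As $h$ has finite order, every derivative of $|h|^{-2d-2}$ is bounded near
    $0$ by a negative power of $|x|$.
    Hence $\rho_i|h|^{-2d-2}$ extends smoothly at $0$, and $\rho_i$ is a smooth
    multiple of $|h|^{2d+2}$.
    In particular, $\rho_i$ is a homogeneous polynomial of degree $d+1$ in the
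    components of $h$ with smooth coefficients.
    Adding this polynomial to $Q_i$, we may assume that
    \begin{equation}\label{eq:exact}
        x_i^NP(x,h(x))=Q_i(x,h(x))\quad\text{for all $x$ near $0$.}
    \end{equation}

    Since $P(0,Y)$ is a non-zero homogeneous polynomial, the directions
    $u\in\sphere{m-1}$ with $P(0,u)\neq0$ are dense.
    We show that such a direction is $N^m$-good.
    The functions $R_i(x,u'):=Q_i(x,u')/P(x,u')$ are smooth near $(0,u)$.
    If $(x,u')$ is near $(0,u)$ and $h(x)=\varepsilon u'$ with $\varepsilon>0$,
    then dividing (\ref{eq:exact}) by $\varepsilon^dP(x,u')$ gives
    \begin{equation}\label{eq:system}
        x_i^N=\varepsilon R_i(x,u'),\quad 1\leq i\leq m.
    \end{equation}
    For fixed $(\varepsilon,u')$, the solutions of (\ref{eq:system}) lie in one
    fiber of the germ at $(0,0,u)\in\R^m\times\R\times\R^m$ of the map
    \begin{equation*}
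        \Gamma(x,\varepsilon,u'):=
        \big((x_i^N-\varepsilon R_i(x,u'))_{1\leq i\leq m},\
        \varepsilon,\ u'-u\big).
    \end{equation*}
    The components of $\Gamma$ generate the same ideal as
    $x_1^N,\ldots,x_m^N$, $\varepsilon$ and the components of $u'-u$.
    The quotient by this ideal is spanned by the $N^m$ monomials $x^a$ with
    $0\leq a_i<N$.

    We now follow the classical argument for finite germs
    \cite[Chapter~VII]{GG73}.
    By the preparation theorem, there is a neighborhood $\mathcal W$ of
    $(0,0,u)$ on which each of the finitely many monomials in $x$ of degree at
    most $N^m$ is of the form $\sum_a x^a\,(g_a\circ\Gamma)$.
    On the intersection of $\mathcal W$ with a fiber of $\Gamma$, the
    polynomials in $x$ of degree at most $N^m$ therefore span a space of
    functions of dimension at most $N^m$.
    Distinct points of a fiber have distinct $x$-coordinates, and on any set of
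    $N^m+1$ points of $\R^m$ these polynomials realize every function.
    So each fiber has at most $N^m$ points in $\mathcal W$.
    This proves (\ref{eq:good}) with $\mu=N^m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
    Let $\lambda_1,\ldots,\lambda_s\in\C\setminus\{0\}$ be the eigenvalues of
    $\ud_0\Phi$. Let $A$ be the $\R$-algebra of real sequences, indexed by
    $k\in\N$, generated by
    \begin{equation*}
        k,\qquad \textup{Re}(\lambda_i^k),\qquad \textup{Im}(\lambda_i^k),
        \qquad 1\leq i\leq s.
    \end{equation*}
    It is finitely generated, hence Noetherian.

    As in \cite{SY14}, every Taylor coefficient of $\Phi^k$, viewed as a
    sequence in $k$, belongs to $A$.
    Indeed, composition with $\Phi$ is a linear automorphism of the space of
    complex-valued jets of any given order at $0\in\R^s$.
    It preserves the filtration by order of vanishing, and it acts on the
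    graded pieces by symmetric powers of the transpose of $\ud_0\Phi$.
    So its eigenvalues are monomials $\lambda^a$, $a\in\N^s$, and none of them
    is zero.
    By the Jordan form, the entries of its $k$-th power are complex linear
    combinations of the sequences $k^j(\lambda^a)^k$.
    The Taylor coefficients of $\Phi^k$ are such entries. They are real, so
    they equal their real parts, which lie in $A$.

    Each Taylor coefficient of $h_k$ is a real polynomial, independent of $k$,
    in finitely many Taylor coefficients of $\Phi^k$.
    Hence there is $H\in A[[x]]^m$ without constant term such that the Taylor
    series of $h_k$ is $H^{\chi_k}$, where $\chi_k:A\to\R$ is evaluation at
    $k$. Let $N$ be given by Lemma~\ref{lem:uniform}.
    By Lemma~\ref{lem:count}, the theorem holds with $\mu=N^m$.
\end{proof}

\section{Chords with finitely many images}\label{se:chords}

In Sections~\ref{se:progressions} and \ref{se:betti}, $M$ is a forward complete
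Finsler manifold of dimension $m$, and $p,q\in M$ are such that $\CLd{\ell}$ is
bounded.

\subsection{Progressions of chords}\label{se:progressions}

A \emph{progression} is a sequence in $Z$ of the form
\begin{equation*}
    w_k=(\tau+kT)v,\quad k\in\N,
\end{equation*}
where $F(v)=1$, the geodesic $t\mapsto\exp_p(tv)$ is $T$-periodic, and
$0<\tau\leq T$.

\begin{lem}\label{lem:structure}
    The set $Z$ is the union of a finite set and finitely many progressions.
    In particular, it is discrete.
\end{lem}

\begin{proof}
    Let $\gamma:[0,1]\to M$ be a non-constant geodesic and let $z\in M$.
    Since $\gamma$ is an immersion, $\gamma^{-1}(z)$ is finite.
    Suppose that a non-constant geodesic $\delta$ with $\delta(0)=z$ satisfies
    $\delta(t_i)=\gamma(s_i)$ for a sequence of non-zero times $t_i\to0$.
    Up to a subsequence, $s_i\to s\in\gamma^{-1}(z)$.
    Passing to the limit in the secant lines, in a chart, shows that
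    $\dot\delta(0)\in\R\dot\gamma(s)$.

    All chords are contained in the union of the images of finitely many of
    them. By the previous remark, the chords parametrized by arc length have
    only finitely many initial velocities at $p$, and only finitely many final
    velocities at $q$.
    Let $v$ be one of the initial velocities.
    The times $t>0$ at which $\exp_p(tv)=q$ form a locally finite set.
    If this set is infinite, two passages through $q$ have the same velocity,
    so the geodesic is periodic, with period $T$ say.
    The corresponding chords then form finitely many progressions, one for each
    passage in $(0,T]$.
\end{proof}

The next lemma is the index estimate of \cite{CJ13}, in the form that we need.

\begin{lem}\label{lem:index}
    For every progression $(w_k)$, there is a constant $C$ such that
    \begin{equation*}
        \#\{k\in\N\ |\ j-m<\ind(w_k)\leq j\}\leq C,\quad\forall j\geq m.
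    \end{equation*}
\end{lem}

\begin{proof}
    If $\ind(kTv)=0$ for all $k\geq1$, then $\ind(w_k)=0$ for all $k$ by
    property (\ref{it:add}), and the set is empty.
    Otherwise $\ind(k_0Tv)\geq1$ for some $k_0\geq1$, and (\ref{it:add}) gives
    $\ind(w_{k+k_0})\geq\ind(w_k)+1$ for all $k$.
    The set then contains at most $m$ integers in each residue class modulo
    $k_0$.
\end{proof}

We fix a chart centered at $q$, and regard the germ of $\exp_p$ at $w\in Z$ as
a germ with values in $(\R^m,0)$.

\begin{lem}\label{lem:mult}
    For every progression $(w_k)$, there is $\mu\in\N$ such that $\exp_p$ has
    generic multiplicity at most $\mu$ at each $w_k$ of finite order.
\end{lem}

\begin{proof}
    Let $\pi:SM\to M$ be the unit tangent bundle and let $\varphi^t$ be the
    geodesic flow. Define the germ $\alpha$ at $(v,0)\in S_pM\times\R$, and the
    germs $\Phi$ and $\beta$ at $v\in SM$, by
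    \begin{equation*}
        \alpha(v',t):=\varphi^t(v'),\qquad
        \Phi:=\varphi^T,\qquad
        \beta:=\pi\circ\varphi^\tau.
    \end{equation*}
    Then $\Phi$ is a germ of diffeomorphism fixing $v$, and
    \begin{equation*}
        \exp_p\big((\tau+kT+t)v'\big)=\beta\circ\Phi^k\circ\alpha(v',t)
    \end{equation*}
    as germs at $(v,0)$.
    The map $(v',t)\mapsto(\tau+kT+t)v'$ is a local diffeomorphism sending
    $(v,0)$ to $w_k$. So Theorem~\ref{thm:local} applies, with $s=2m-1$.
\end{proof}

\subsection{Bounding the Betti numbers of the loop space}\label{se:betti}

The idea is to move $q$ slightly in a good direction.
This makes all chords non-degenerate, and each of them splits into a bounded
number of new ones.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
    Suppose that $\CLd{\ell}$ is bounded and that every progression contains
    only finitely many chords of infinite order.
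    We show that $\dim H_j(\Omega_{p,q};\K)$ is bounded for large $j$, for
    every field $\K$. Set
    \begin{equation*}
        Z_j:=\{w\in Z\ |\ j-m<\ind(w)\leq j\}.
    \end{equation*}
    By Lemma~\ref{lem:structure}, all but finitely many elements of $Z$ have
    finite order and belong to one of finitely many progressions.
    The exceptions have bounded index.
    By Lemmas~\ref{lem:index} and \ref{lem:mult}, there are therefore
    $j_0\geq m$, $C$ and $\mu$ such that, for all $j\geq j_0$, the set $Z_j$
    has at most $C$ elements and $\exp_p$ has generic multiplicity at most
    $\mu$ at each of them.

    Fix $j\geq j_0$ and a finite dimensional subspace
    $V\subset H_j(\Omega_{p,q};\K)$.
    The classes of $V$ are represented by cycles in $\Omega^{\ell_0}_{p,q}$ for
    some $\ell_0$.
    For $q'$ in a small closed ball of the chart, appending the straight
    segment from $q$ to $q'$ is a homotopy equivalence
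    $\Omega_{p,q}\to\Omega_{p,q'}$.
    It sends $\Omega^{\ell_0}_{p,q}$ into $\Omega^{\ell}_{p,q'}$ for some
    $\ell$ independent of $q'$. Hence
    \begin{equation}\label{eq:lower}
        \dim V\leq\dim H_j(\Omega^{\ell}_{p,q'};\K).
    \end{equation}

    A finite intersection of open dense sets is non-empty, so there is a
    direction $u\in\sphere{m-1}$ that is $\mu$-good at every $w\in Z_j$.
    Let $W_w\subset T_pM$ be a neighborhood of $w$ as in (\ref{eq:good}).
    By Sard's theorem, there are regular values $q_i\neq p$ of $\exp_p$ that
    read $\varepsilon_iu_i$ in the chart, with $\varepsilon_i\to0^+$ and
    $u_i\to u$ in $\sphere{m-1}$.

    We claim that, for large $i$, every $w'\in\exp_p^{-1}(q_i)$ with
    $F(w')<\ell$ and $\ind(w')=j$ lies in $W_w$ for some $w\in Z_j$.
    If not, a subsequence of counterexamples converges to some
    $w\in\exp_p^{-1}(q)$. By property (\ref{it:semi}), $w\neq0$ and
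    $\ind(w)\leq j\leq\ind(w)+m-1$. So $w\in Z_j$, and the counterexamples
    eventually lie in $W_w$, which is absurd.

    For large $i$, each $W_w$ contains at most $\mu$ preimages of $q_i$.
    The Morse inequalities (\ref{it:morse}) and (\ref{eq:lower}) now give
    $\dim V\leq C\mu$. As $V$ is arbitrary,
    \begin{equation*}
        \dim H_j(\Omega M;\K)\leq C\mu,\quad\forall j\geq j_0.\qedhere
    \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
    Suppose that $\CLd{\ell}$ is bounded.
    By Lemma~\ref{lem:structure}, every $w\in Z$ is an isolated solution of the
    analytic equation $\exp_p(w)=q$, so it has finite order.
    This contradicts Theorem~\ref{thm:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
    A closed manifold of dimension $m\geq2$ is not homotopy-equivalent to the
    circle, so $\pi_1(M)$ is finite by
    Proposition~\ref{prop:known}(\ref{it:allais}).
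    The universal cover $\widetilde M$ is thus closed.
    The space $\Omega\widetilde M$ is a component of $\Omega M$, and its Betti
    numbers are finite \cite{Ser51}.
    By Theorem~\ref{thm:analytic}, they are bounded over every field.

    McCleary \cite{McC87} proved that if $X$ is a simply connected finite
    complex, $r$ is a prime, and the algebra $H^*(X;\Z/r)$ requires at least
    two generators, then the Betti numbers of $\Omega X$ over $\Z/r$ are
    unbounded.
    Hence, for every prime $r$, the algebra $H^*(\widetilde M;\Z/r)$ is
    generated by one element, of degree at least $2$.
    In particular, it is never non-zero in two consecutive degrees, so
    $H^*(\widetilde M;\Z)$ has no $r$-torsion.
    It follows that $H^*(\widetilde M;\Z)$ is $\Z$ in the degrees
    $0,d,2d,\ldots,m$ for some $d\geq2$, and is zero in the other degrees.
    If $\xi$ generates $H^d(\widetilde M;\Z)$, then $\xi^i$ is non-zero modulo
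    every prime for $id\leq m$. Therefore
    \begin{equation*}
        H^*(\widetilde M;\Z)\simeq\Z[\xi]/(\xi^{m/d+1}).
    \end{equation*}
    By the classical restrictions on truncated polynomial cohomology rings
    (see \cite[Chapter~7]{Bes78}), either $m=d$, or $d\in\{2,4\}$, or $d=8$ and
    $m=16$. These are the rings of the compact rank one symmetric spaces.
\end{proof}

The same proof applies to a smooth metric whenever no closed geodesic carries
infinitely many chords of infinite order.

\subsection{Chords of infinite order}\label{se:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
    We first choose a smooth function $f:\R/2\pi\Z\to\R$ such that every
    $-1/k$, $k\geq1$, is a regular value and the numbers
    $z_k:=\#f^{-1}(-1/k)$ are unbounded.
    Start with a smooth function equal to $-2^{-i}$ on disjoint intervals
    $I_i$, $i\geq1$. On each $I_i$, add an oscillation with at least $i$
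    changes of sign, small enough for the sum to be smooth.
    By Sard's theorem, the result has regular values $y_k$ as close to $-1/k$
    as we wish. If they are close enough, $y_{2^i}$ has at least $i$ preimages,
    and some diffeomorphism of $\R$ sends every $y_k$ to $-1/k$.
    Composing with it gives $f$.

    Write the points of $\sphere{3}\subset\R\times\R^3$ as $(\cos t,y)$ with
    $y=\sigma\sin t$, $t\in[0,\pi]$ and $\sigma\in\sphere{2}$.
    Let $p$ and $q$ be the poles $t=0$ and $t=\pi$.
    Let $(r,\theta)$ be polar coordinates on $\sphere{2}$ centered at a point
    $\sigma_0$.
    Take a smooth function $a$ with compact support in $(0,\pi)$ and integral
    $1$. Take a smooth function $G$ on $\sphere{2}$ with $2|a(t)G(\sigma)|<1$
    everywhere and
    \begin{equation*}
        G(\sigma)=e^{-1/r},\qquad G(-\sigma)=e^{-1/r}(f(\theta)-1)
    \end{equation*}
    for $\sigma$ near $\sigma_0$. The metric is
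    \begin{equation*}
        \frac{\ud t^2}{1-2a(t)G(\sigma)}+\sin^2t\ \ud\sigma^2 .
    \end{equation*}
    It is round near the poles, and it agrees with the round metric to infinite
    order along the great circle formed by the meridians $\pm\sigma_0$.
    This circle is a closed geodesic, and it carries the chords
    $w_k:=(2k+1)\pi\sigma_0$.
    By the Euler--Lagrange equations, along any geodesic the angular momentum
    $J:=y\times\dot y$ satisfies
    \begin{equation}\label{eq:J}
        \dot J=\frac{a(t)\,\dot t^2}{(1-2aG)^2}\ \sigma\times\nabla G(\sigma).
    \end{equation}

    Fix $k$; the implied constants below may depend on it.
    Consider the geodesic leaving $p$ with velocity $\sigma$, at small distance
    $r$ from $\sigma_0$, and set $\eta:=r^{-4}e^{-1/r}$.
    Within distance $r^2$ of $\pm\sigma$, the function $G$ and its first two
    derivatives are $O(\eta)$.
    By Gronwall's lemma, up to time $(2k+2)\pi$ the geodesic stays
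    $O(\eta)$-close in the $C^1$ sense to the round geodesic with the same
    initial velocity.
    Before it passes near $q$ at time about $(2k+1)\pi$, it follows the
    meridian $\sigma$ exactly $k+1$ times and the meridian $-\sigma$ exactly
    $k$ times. Integrating (\ref{eq:J}), we find that during this passage
    \begin{gather*}
        J=\sigma\times\nabla G_k(\sigma)+O(\eta^2),\\
        G_k(\sigma):=(k+1)G(\sigma)+kG(-\sigma)=e^{-1/r}(1+kf(\theta)).
    \end{gather*}
    Let $t_k(\sigma)$ be the time near $(2k+1)\pi$ at which $y\cdot\dot y=0$.
    It is smooth in $\sigma$ by the implicit function theorem.
    At that time $y=O(\eta)$ and $\dot y=-\sigma+O(\eta)$, so
    $y=\nabla G_k(\sigma)+O(\eta^2)$.
    Using $y$ as a chart around $q$, we obtain, as $(\sigma,s)\to(\sigma_0,0)$,
    \begin{equation*}
        \exp_p\big((t_k(\sigma)+s)\sigma\big)
        =\nabla G_k(\sigma)-s\sigma+O(\eta^2)+o(|s|).
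    \end{equation*}

    The function $1+kf$ and its derivative have no common zero, so
    $|\nabla G_k|\geq c\,e^{-1/r}$ for some $c>0$.
    As $\nabla G_k(\sigma)$ is orthogonal to $\sigma$, the error terms are
    negligible compared with the norm of $\nabla G_k(\sigma)-s\sigma$.
    Hence $w_k$ is isolated in $\exp_p^{-1}(q)$, and the local degree of
    $\exp_p$ at $w_k$ is, up to sign, the index of the vector field
    $\nabla G_k$ at $\sigma_0$.
    For $k\geq1$, this index is $1$ plus the winding number of
    $\theta\mapsto(1+kf(\theta),kf'(\theta))$, that is, $1-z_k/2$.
    These numbers are unbounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM93}
R.~Achilles and M.~Manaresi,
\emph{Multiplicity for ideals of maximal analytic spread and intersection
theory}, J. Math. Kyoto Univ. \textbf{33} (1993), 1029--1046.

\bibitem{All20}
S.~Allais, \emph{On the growth rate of geodesic chords},
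Differential Geom. Appl. \textbf{73} (2020), 101668.

\bibitem{Arn93}
V.~I. Arnold, \emph{Bounds for Milnor numbers of intersections in holomorphic
dynamical systems}, Topological methods in modern mathematics,
Publish or Perish, Houston, 1993, pp.~379--390.

\bibitem{BCS}
D.~Bao, S.-S. Chern, and Z.~Shen,
\emph{An introduction to Riemann--Finsler geometry}, Springer, 2000.

\bibitem{Bes78}
A.~L. Besse, \emph{Manifolds all of whose geodesics are closed},
Springer, 1978.

\bibitem{Bin15}
G.~Binyamini, \emph{Finiteness properties of formal Lie group actions},
Transform. Groups \textbf{20} (2015), 939--952.

\bibitem{CJ13}
E.~Caponio and M.~A. Javaloyes, \emph{A remark on the Morse theorem about
infinitely many geodesics between two points}, arXiv:1105.3923.

\bibitem{CJM10}
E.~Caponio, M.~A. Javaloyes, and A.~Masiello, \emph{Morse theory of causal
geodesics in a stationary spacetime via Morse theory of geodesics of a Finsler
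metric}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010),
857--876; Addendum, \textbf{30} (2013), 961--968.

\bibitem{GG73}
M.~Golubitsky and V.~Guillemin,
\emph{Stable mappings and their singularities}, Springer, 1973.

\bibitem{GM69}
D.~Gromoll and W.~Meyer, \emph{Periodic geodesics on compact Riemannian
manifolds}, J. Differential Geom. \textbf{3} (1969), 493--510.

\bibitem{Mal66}
B.~Malgrange, \emph{Ideals of differentiable functions},
Oxford University Press, 1966.

\bibitem{Mat86}
H.~Matsumura, \emph{Commutative ring theory},
Cambridge University Press, 1986.

\bibitem{McC87}
J.~McCleary, \emph{On the mod $p$ Betti numbers of loop spaces},
Invent. Math. \textbf{87} (1987), 643--654.

\bibitem{Mil63}
J.~Milnor, \emph{Morse theory}, Princeton University Press, 1963.

\bibitem{SY14}
A.~L. Seigal and S.~Yakovenko, \emph{Local dynamics of intersections:
V.~I.~Arnold's theorem revisited}, Israel J. Math. \textbf{201} (2014),
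813--833.

\bibitem{Ser51}
J.-P. Serre, \emph{Homologie singuli\`ere des espaces fibr\'es. Applications},
Ann. of Math. (2) \textbf{54} (1951), 425--505.

\bibitem{SS74}
M.~Shub and D.~Sullivan, \emph{A remark on the Lefschetz fixed point formula
for differentiable maps}, Topology \textbf{13} (1974), 189--191.

\bibitem{Tan82}
M.~Tanaka, \emph{On the existence of infinitely many isometry-invariant
geodesics}, J. Differential Geom. \textbf{17} (1982), 171--184.

\end{thebibliography}

\end{document}
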